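\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sch}{{\rm Schur}}
\newcommand{\cb}{{\rm cb}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\osc}{osc}

\title[Automatic complete boundedness of Fourier multipliers]{Automatic complete boundedness of Fourier multipliers on connected and other locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
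Let $G$ be a locally compact group in which every open abelian subgroup has an amenable centralizer; for instance any connected group, or any linear algebraic group over a local field. Then every multiplier $m$ of the Fourier algebra of $G$ is completely bounded and
\[
\Vert m \Vert_{M_0A(G)} = \Vert m \Vert_{MA(G)}.
\]
For $G = {\rm SL}(2,\R)$ this is a theorem of Losert. If $G$ is unimodular without open abelian subgroups, then the norm of an $L^p$-Fourier multiplier with continuous symbol dominates the completely bounded norm of the associated Schur multiplier. This determines the non-discrete, second countable, unimodular amenable groups on which all $L^p$-Fourier multipliers are completely bounded.
\end{abstract}

\maketitle

\section{Introduction}

A basic fact of Euclidean harmonic analysis is that a Fourier multiplier on $L^1$ is the convolution with a finite measure. In particular it acts, with the same norm, on matrix valued functions. For a non-abelian locally compact group $G$ the role of $L^1$ is taken by Eymard's Fourier algebra $A(G)$ \cite{Eymard}, and the scalar and matrix valued problems lead to two classes of symbols. The first is the algebra $MA(G)$ of all functions $m$ for which
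\[
T_m: \lambda(g) \mapsto m(g) \lambda(g), \qquad g \in G,
\]
extends to a normal map on the group von Neumann algebra $L^\infty(\Gh)$. The second is the subalgebra $M_0A(G)$ of those $m$ for which $T_m$ is completely bounded. Since the work of De Canni\`ere, Cowling and Haagerup \cite{DCH}, \cite{CowlingHaagerup} the second class has been the main tool in the study of approximation properties of groups. Its elements are the continuous Herz-Schur multipliers \cite{BozejkoFendler}, and so they admit a Hilbert space factorization. No such description of $MA(G)$ is available in general, and it is an old problem to decide for which groups the two classes agree.

They agree if $G$ is amenable, as both then equal the Fourier-Stieltjes algebra. Bo\.zejko \cite{Bozejko} showed that they differ for non-abelian free groups, and in \cite{HSS} this was shown to happen already for radial symbols. For a connected semi-simple Lie group with finite center and maximal compact subgroup $K$, the two classes have the same bi-$K$-invariant elements \cite[Proposition 1.6]{CowlingHaagerup}. For arbitrary symbols the main result is due to Losert \cite{Losert}, who proved in unpublished work that $MA(G) = M_0A(G)$ for $G = {\rm SL}(2,\R)$. To our knowledge the problem has remained open for every non-compact simple Lie group that is not locally isomorphic to ${\rm SL}(2,\R)$.

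The same question can be asked on the non-commutative $L^p$-spaces $L^p(\Gh)$ with $1 < p < \infty$, $p \neq 2$. Here the answer is negative for every infinite abelian group, by results of Pisier \cite{Pisier} and Arhancet \cite{Arhancet}. The distinction matters since the transference from Fourier to Schur multipliers \cite{NeuwirthRicard}, \cite{CaspersDeLaSalle} starts from a completely bounded multiplier, and it is through this transference that the rigidity theorems of \cite{LafforgueDeLaSalle}, \cite{PRS} apply to Fourier multipliers.

\vspace{0.3cm}

In this paper we solve the problem on $MA(G)$ for all connected groups, and for a much larger class.

\begin{theorem}\label{Thm=Main}
Let $G$ be a locally compact group such that the centralizer of every open abelian subgroup of $G$ is amenable. Then $MA(G) = M_0A(G)$ and for every $m \in MA(G)$ we have
\[
\Vert T_m: L^\infty(\Gh) \rightarrow L^\infty(\Gh) \Vert_{\cb} = \Vert T_m: L^\infty(\Gh) \rightarrow L^\infty(\Gh) \Vert.
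\]
\end{theorem}

The hypothesis is void if $G$ has no open abelian subgroup. It holds for all almost connected groups, all linear algebraic groups over local fields and the automorphism groups of regular trees. For a discrete group it is amenability, and for linear groups it is also necessary (Corollary \ref{Cor=Linear}). Our second theorem covers finite exponents as well.

\begin{theorem}\label{Thm=MainLp}
Let $G$ be a locally compact group without open abelian subgroups. Let $1 < p \leq \infty$, and assume that $G$ is unimodular if $p < \infty$. Then for every continuous $L^p$-Fourier multiplier $m$, all $g_1, \ldots, g_n \in G$ and every matrix $c \in M_n(\C)$ we have
\begin{equation}\label{Eqn=MainLp}
\Vert [ m(g_i g_j^{-1}) c_{ij} ]_{i,j} \Vert_{S_p^n} \leq \Vert T_m: L^p(\Gh) \rightarrow L^p(\Gh) \Vert \, \Vert c \Vert_{S_p^n}.
\end{equation}
\end{theorem}

It follows that on ${\rm SU}(2)$ or on the Heisenberg group, in contrast to $\mathbb{T}$ or $\R^n$, every $L^p$-Fourier multiplier is completely bounded. The precise dichotomy is Corollary \ref{Cor=Amenable}.

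Our local estimates resemble the mechanism behind Caspers' Sobolev estimate for radial multipliers \cite[Sections 4 and 5]{Caspers}. There the symbol is regularized by a convolution and $T_m$ is written as a slice $(\varphi_m \otimes \id) \circ \Delta$ of the comultiplication. The slice is controlled by the $L^2$-smoothness of the symbol, and the result is interpolated with the bound on $L^2(\Gh)$. In \cite{Caspers} this serves to construct multipliers. We estimate such a slice near a single point of $G$, with an $L^2$-modulus of continuity in place of the Casimir operator. This shows that $T_m$ is almost the scalar $m(g)$ on operators supported close to $g$, \emph{uniformly} over all such operators. Hence for any $x$ supported close to the identity the map
\begin{equation}\label{Eqn=IntroEmbedding}
c \mapsto \sum_{i,j} c_{ij} \, \lambda(g_i) \, x \, \lambda(g_j)^\ast
\end{equation}
almost intertwines the Schur multiplier with $T_m$. Further slices of $\Delta$ give the lower bounds that we need.

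The new ingredient is that $x$ can be chosen so that \eqref{Eqn=IntroEmbedding} is almost isometric. The matrix amplification is thus found inside $L^p(\Gh)$ itself. We obtain $x$ by applying a theorem of Connes \cite{Connes} on properly outer automorphisms to a discrete group of infinitesimal elements of $G$. No structure theory and no description of the unitary dual is needed. Two earlier results in which hidden matrix algebras force complete boundedness should be mentioned. De Canni\`ere and Haagerup \cite{DCH} proved that $m \in M_0A(G)$ if and only if $m \otimes 1 \in MA(G \times {\rm SU}(2))$, and Ricard \cite{Ricard} used a phenomenon of this kind on quantum tori. The passage from generic to arbitrary tuples $(g_i)_i$ resembles the proof by Lafforgue and de la Salle \cite[Section 1]{LafforgueDeLaSalle} that Schur multipliers over a non-atomic space are completely bounded.

\vspace{0.3cm}

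\noindent {\bf Structure of the paper.} Section \ref{Sect=Prelim} fixes notation and states the results that we cite. In Section \ref{Sect=Local} we derive the local estimates from the comultiplication. The operators $x$ are constructed in Section \ref{Sect=Rokhlin}. Both main theorems are proved in Section \ref{Sect=Conclusion}. Section \ref{Sect=Examples} gives examples, converses and consequences.

\section{Preliminaries}\label{Sect=Prelim}

Inner products are linear in the first variable. We write $S_p^n$ for $M_n(\C)$ with the Schatten $p$-norm and $e_{i,j}$ for matrix units.

\subsection{Locally compact groups}
Throughout, $G$ is a locally compact Hausdorff group with identity $e$ and left Haar measure $\vert \cdot \vert$. A \emph{neighbourhood} is a neighbourhood of $e$. We write $C_c(U)$ for the continuous functions on $G$ with compact support contained in $U$, and $\C[G]$ for the $\ast$-algebra of finitely supported measures. For every neighbourhood $W$ and every $\epsilon > 0$ there are compact neighbourhoods $U, V$ with
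\begin{equation}\label{Eqn=UV}
UV \subseteq W, \qquad \vert UV \vert \leq (1+\epsilon) \vert V \vert.
\end{equation}
Indeed, take $V$ inside the interior of $W$. By outer regularity there is an open set $O$ with $V \subseteq O \subseteq W$ and $\vert O \vert \leq (1+\epsilon) \vert V \vert$, and by compactness $UV \subseteq O$ for $U$ small enough.

The centralizer of a set $\Sigma \subseteq G$ is denoted by $C_G(\Sigma)$. The \emph{quasi-center} of $G$ \cite{BurgerMozes} is the normal subgroup
\[
Q = \{ g \in G \mid C_G(g) \textrm{ is open} \}.
\]
It need not be closed.

\subsection{Group von Neumann algebras}
Let $\lambda$ be the left regular representation of $G$, extended to finite measures, and let $L^\infty(\Gh) = \lambda(G)''$. The comultiplication $\Delta$ is the normal $\ast$-homomorphism with $\Delta(\lambda(g)) = \lambda(g) \otimes \lambda(g)$. If a subgroup $\Lambda$ is considered with the discrete topology, then $\lambda_\Lambda$ denotes its regular representation on $\ell^2(\Lambda)$.

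{\it Whenever an exponent $p < \infty$ occurs we assume that $G$ is unimodular.} Then $L^p(\Gh)$ is the $L^p$-space of the Plancherel trace, with norm $\Vert \cdot \Vert_p$. For $2 \leq p < \infty$ we have
\begin{equation}\label{Eqn=Trivial}
\Vert \lambda(f) \Vert_p \leq \max( \Vert f \Vert_{L^1(G)}, \Vert f \Vert_{L^2(G)} ).
\end{equation}
Matrices over $L^p(\Gh)$ are normed using the non-normalized trace on $M_n(\C)$.

\subsection{Fourier multipliers}\label{Sect=Multipliers}
The Fourier algebra $A(G)$ consists of the functions $u(g) = \langle \lambda(g) \xi, \eta \rangle$ with $\xi, \eta \in L^2(G)$. Each $u \in A(G)$ defines a normal functional $\varphi_u: \lambda(g) \mapsto u(g)$, and $\Vert u \Vert_{A(G)} = \Vert \varphi_u \Vert$. A coefficient $\langle \pi(\cdot) \xi, \eta \rangle$ of a multiple $\pi$ of $\lambda$ lies in $A(G)$ and has norm at most $\Vert \xi \Vert \Vert \eta \Vert$. We say that $m$ is \emph{locally in $A(G)$} if on each compact set it agrees with an element of $A(G)$. This property is stable under left and right translations.

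The $L^\infty$-Fourier multipliers are by definition the elements of $MA(G)$. They multiply $A(G)$ into itself, so they are locally in $A(G)$. For $1 < p < \infty$, a function $m \in L^\infty(G)$ is an $L^p$-Fourier multiplier if the operator $T_m: \lambda(f) \mapsto \lambda(mf)$ on $L^2(\Gh)$ is bounded for the $L^p$-norm on $L^2(\Gh) \cap L^p(\Gh)$. We abbreviate its norm by $\Vert T_m \Vert_{p \to p}$ and we set $\Vert T_m \Vert_{\cb, p} = \sup_n \Vert \id_{M_n} \otimes T_m \Vert_{p \to p}$. Taking adjoints replaces $(m,p)$ by $(\overline{m}, p')$ and preserves both norms. The same is true for Schur multipliers, so it will suffice to treat $p \geq 2$.

Let $2 \leq p < \infty$ and let $\phi \in C_c(G)$ be positive with integral $1$. Then
\[
T_{\phi \ast m}(y) = \int_G \phi(t) \lambda(t) T_m(\lambda(t)^\ast y) dt, \qquad y \in L^2(\Gh),
\]
and therefore
\begin{equation}\label{Eqn=Regularize}
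\Vert T_{\phi \ast m} \Vert_{p \to p} \leq \Vert T_m \Vert_{p \to p}.
\end{equation}
Moreover $\phi \ast m$ is locally in $A(G)$. Indeed, on a given compact set it equals $\langle \lambda(\cdot) \xi, \phi \rangle$, where $\xi$ is the restriction of $t \mapsto m(t^{-1})$ to a large enough compact set.

\subsection{Schur multipliers}
For $m: G \rightarrow \C$ bounded and continuous, let $\Vert m \Vert_{\Sch, p}$ be the supremum of the norms of the maps
\[
S_p^n \rightarrow S_p^n: c \mapsto [m(g_i g_j^{-1}) c_{ij}]_{i,j},
\]
over all $n$ and all $g_1, \ldots, g_n \in G$, repetitions allowed. By \cite{BozejkoFendler} (see also \cite[Section 0]{CowlingHaagerup}), $m$ lies in $M_0A(G)$ if and only if $\Vert m \Vert_{\Sch, \infty} < \infty$, and
\begin{equation}\label{Eqn=BF}
\Vert T_m \Vert_{\cb, \infty} = \Vert m \Vert_{\Sch, \infty}.
\end{equation}
For second countable $G$ the number $\Vert m \Vert_{\Sch, p}$ is the completely bounded norm of the Herz-Schur multiplier on $S_p(L^2(G))$ \cite[Theorem 1.19]{LafforgueDeLaSalle}. If $G$ is moreover amenable, the main result of \cite{CaspersDeLaSalle} gives
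\begin{equation}\label{Eqn=CS}
\Vert T_u \Vert_{\cb, p} = \Vert u \Vert_{\Sch, p}, \qquad u \in A(G).
\end{equation}
We use \eqref{Eqn=CS} only in Corollary \ref{Cor=Amenable}.

\subsection{Properly outer automorphisms}
An automorphism $\alpha$ of a von Neumann algebra $B$ is \emph{properly outer} if $y = 0$ is the only $y \in B$ with $y \alpha(b) = b y$ for all $b \in B$. Equivalently, $\alpha$ is not inner on any non-zero invariant direct summand \cite{Kallman}.

\begin{theorem}[{\cite[Theorem 1.2.1]{Connes}}]\label{Thm=Connes}
Let $\alpha$ be a properly outer automorphism of a countably decomposable von Neumann algebra $B$. For every non-zero projection $q_0 \in B$ and every $\delta > 0$ there is a non-zero projection $q \leq q_0$ in $B$ with $\Vert q \alpha(q) \Vert \leq \delta$.
\end{theorem}

\section{Local estimates from the comultiplication}\label{Sect=Local}

In this section $2 \leq p \leq \infty$. We begin with the simplest form of a slicing and interpolation argument that also appears in \cite{Caspers}. In this form the estimate is well known.

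\begin{lemma}\label{Lem=Slice}
For $u \in A(G)$ we have $\Vert T_u \Vert_{p \to p} \leq \Vert u \Vert_{A(G)}$.
\end{lemma}
\begin{proof}
For $p = \infty$ this follows from $T_u = (\varphi_u \otimes \id) \circ \Delta$. For $p = 2$ the norm is $\Vert u \Vert_{L^\infty(G)} \leq \Vert u \Vert_{A(G)}$. Now interpolate.
\end{proof}

For compact neighbourhoods $U, V$ we set
\[
\psi_{U,V}(g) = \vert V \vert^{-1} \langle \lambda(g) 1_V, 1_{UV} \rangle.
\]
This function equals $1$ on $U$, it vanishes outside $UVV^{-1}$, and its norm in $A(G)$ is at most $(\vert UV \vert / \vert V \vert)^{1/2}$. For $\xi \in L^2(G)$ and a neighbourhood $W$ put
\[
\osc_W(\xi) = \sup_{t \in W} \Vert \lambda(t) \xi - \xi \Vert.
\]
The next theorem is a local Sobolev estimate of order one. On a Lie group, with $U = V$ a ball of radius $r \leq 1$, its right hand side is controlled by $r$ times first order $L^2$-Sobolev norms of $\xi$ and $\eta$. It may also be read as a quantitative form of Eymard's theorem that points are sets of spectral synthesis \cite{Eymard}.

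\begin{theorem}\label{Thm=Sobolev}
Let $u = \langle \lambda(\cdot) \xi, \eta \rangle$ and let $U, V$ be compact neighbourhoods. For every $x \in \lambda(C_c(U))$ we have
\[
\Vert T_u(x) - u(e) x \Vert_p \leq \left( \frac{\vert UV \vert}{\vert V \vert} \right)^{\frac{1}{2}} \Big( \osc_{UV}(\xi) \Vert \eta \Vert + \Vert \xi \Vert \osc_{UV}(\eta) \Big) \Vert x \Vert_p.
\]
\end{theorem}
\begin{proof}
Realize $\pi = \lambda \otimes \lambda$ on $L^2(G; L^2(G))$ by $(\pi(g) F)(t) = \lambda(g) F(g^{-1} t)$. By Fell absorption $\pi$ is a multiple of $\lambda$. Consider the vectors
\[
\begin{aligned}
F_0(t) &= 1_V(t) \xi, & F_1(t) &= 1_V(t) \lambda(t) \xi, \\
H_0(t) &= 1_{UV}(t) \eta, & H_1(t) &= 1_{UV}(t) \lambda(t) \eta.
\end{aligned}
\]
With $\psi = \psi_{U,V}$ we have
\[
\langle \pi(g) F_0, H_0 \rangle = \vert V \vert \psi(g) u(g), \qquad \langle \pi(g) F_1, H_1 \rangle = \vert V \vert \psi(g) u(e).
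\]
Hence
\[
\begin{split}
\Vert (u - u(e)) \psi \Vert_{A(G)} & \leq \vert V \vert^{-1} \big( \Vert F_0 - F_1 \Vert \Vert H_0 \Vert + \Vert F_1 \Vert \Vert H_0 - H_1 \Vert \big) \\
& \leq ( \vert UV \vert / \vert V \vert )^{\frac{1}{2}} \big( \osc_{UV}(\xi) \Vert \eta \Vert + \Vert \xi \Vert \osc_{UV}(\eta) \big).
\end{split}
\]
As $\psi = 1$ on $U$ we have $T_u(x) - u(e) x = T_{(u - u(e)) \psi}(x)$, and Lemma \ref{Lem=Slice} applies.
\end{proof}

\begin{corollary}\label{Cor=Freeze}
Let $m$ be an $L^p$-Fourier multiplier that is locally in $A(G)$. Let $g, h \in G$ and $\epsilon > 0$. There is a neighbourhood $U$ such that for all $x \in \lambda(C_c(U))$,
\[
\Vert T_m( \lambda(g) x \lambda(h) ) - m(gh) \lambda(g) x \lambda(h) \Vert_p \leq \epsilon \Vert x \Vert_p.
\]
\end{corollary}
\begin{proof}
Take $u \in A(G)$ with $u(t) = m(gth)$ for $t$ near $e$. For $U$ small enough we have $T_m(\lambda(g) x \lambda(h)) = \lambda(g) T_u(x) \lambda(h)$. Since $\lambda$ is strongly continuous, \eqref{Eqn=UV} allows us to make the constant in Theorem \ref{Thm=Sobolev} less than $\epsilon$.
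\end{proof}

We also need two lower bounds. The second one is only used for groups that have an open abelian subgroup.

\begin{lemma}\label{Lem=Lower}
Let $\nu \in \C[G]$ with $\nu(e) = 1$. There is a neighbourhood $U$ such that $\Vert x \Vert_p \leq 2 \Vert \lambda(\nu) x \Vert_p$ for all $x \in \lambda(C_c(U))$.
\end{lemma}
\begin{proof}
Let $W$ be a symmetric neighbourhood such that $W^3$ meets the support of $\nu$ only in $e$. Take $U, V$ as in \eqref{Eqn=UV} with $\epsilon = 3$. Then $\psi = \psi_{U,V}$ equals $1$ on $U$ and vanishes on $kU$ for every $k \neq e$ in the support of $\nu$. So $T_\psi(\lambda(\nu) x) = x$, while $\Vert \psi \Vert_{A(G)} \leq 2$.
\end{proof}

\begin{lemma}\label{Lem=MatrixLower}
Let $\Lambda$ be a finitely generated subgroup of $Q$, let $Z \in M_n(\C[\Lambda])$ and let $0 < \epsilon < 1$. There is a neighbourhood $U$ such that for all $x \in \lambda(C_c(U))$,
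\[
\Vert \lambda(Z) (1 \otimes x) \Vert_\infty \geq (1 - \epsilon) \Vert \lambda_\Lambda(Z) \Vert \, \Vert x \Vert_\infty.
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the union of the supports of the entries of $Z$. Choose a finite set $E \subseteq \Lambda$ such that the compression of $\lambda_\Lambda(Z)$ to $\C^n \otimes \ell^2(E)$ has norm at least $(1-\epsilon)^{1/2} \Vert \lambda_\Lambda(Z) \Vert$. The subgroup $C_G(\Lambda)$ is open. So by \eqref{Eqn=UV} there are compact neighbourhoods $U, V \subseteq C_G(\Lambda)$ such that the sets $sUV$ with $s \in E \cup \Sigma E$ are pairwise disjoint and
\[
\kappa := (\vert V \vert / \vert UV \vert)^{\frac{1}{2}} \geq (1-\epsilon)^{\frac{1}{2}}.
\]
Define isometries $J_1, J_2: \ell^2(E) \rightarrow L^2(G)$ by $J_1 \delta_s = \vert V \vert^{-1/2} 1_{sV}$ and $J_2 \delta_s = \vert UV \vert^{-1/2} 1_{sUV}$. For $r \in \Sigma$, $t \in U$ and $s \in E$ we have $rtsV = rstV \subseteq rsUV$. It follows that $J_2^\ast \lambda(rt) J_1 = \kappa \sum_s e_{rs,s}$, where the sum runs over $s \in E \cap r^{-1} E$. Integrating over $t$ gives, for $x \in \lambda(C_c(U))$,
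\[
(J_2^\ast \otimes 1) \Delta( \lambda(r) x ) (J_1 \otimes 1) = \kappa \sum_s e_{rs,s} \otimes \lambda(r) x = \kappa \, D \Big( \sum_s e_{rs,s} \otimes x \Big) D^\ast.
\]
Here $D$ is the unitary $\sum_{s \in E} e_{s,s} \otimes \lambda(s)$, and we used that $x$ commutes with $\lambda(\Lambda)$. The matrix $\sum_s e_{rs,s}$ is the compression of $\lambda_\Lambda(r)$ to $\ell^2(E)$. Applying the complete contraction $D^\ast (J_2^\ast \otimes 1) \Delta(\cdot) (J_1 \otimes 1) D$ to the entries of $\lambda(Z)(1 \otimes x)$ proves the lemma.
\end{proof}

\section{A Rokhlin type theorem near the identity}\label{Sect=Rokhlin}

In this section we construct operators that are supported arbitrarily close to $e$ and are almost orthogonal to finitely many of their conjugates. An element of $Q$ commutes with all operators of small support, so it has to be excluded. Theorem \ref{Thm=Rokhlin} shows that there is no other obstruction. We first translate the hypotheses of the main theorems into properties of $Q$. Part (i) is in the spirit of Shalev's theorem on profinite groups with finite conjugacy classes \cite{Shalev}.

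\begin{lemma}\label{Lem=QuasiCenter}
\begin{enumerate}[(i)]
\item If $G$ has no open abelian subgroup, then the tuples whose entries lie in pairwise distinct cosets of $Q$ are dense in $G^n$.
\item If $G$ has an open abelian subgroup and the centralizer of every such subgroup is amenable, then $Q$ is amenable as a discrete group.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix a compact neighbourhood $K$. For $r \geq 0$ let $Q_r$ be the set of $g \in G$ for which $\{ l g l^{-1} \mid l \in K \}$ has at most $r$ elements. Each $Q_r$ is closed, and $Q \subseteq \bigcup_r Q_r$ since $K$ is compact. We claim that each $Q_r$ has empty interior.

If not, let $r \geq 1$ be minimal such that $Q_r$ has interior points, and take an interior point $g$ of $Q_r$ outside $Q_{r-1}$. Choose $l_1 = e, l_2, \ldots, l_r \in K$ such that the elements $l_s g l_s^{-1}$ are distinct. Then
\[
W := K \cap C_G(g) = K \setminus \bigcup_{s \geq 2} l_s C_G(g)
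\]
is a compact neighbourhood. For $h$ close enough to $g$ we have $h \in Q_r$ and the elements $l_s h l_s^{-1}$ are distinct, so they exhaust the $K$-conjugates of $h$. By compactness of $W$ we also have, for $h$ close enough to $g$, that $l h l^{-1} \neq l_s h l_s^{-1}$ for all $l \in W$ and $s \geq 2$. Thus every such $h$ commutes with $W$. So the subgroup $C_G(W)$ is open, and $W \cap C_G(W)$ generates an open abelian subgroup. This contradiction proves the claim.

Hence $Q$ is meagre. By Baire's theorem no non-empty open set is covered by finitely many cosets of $Q$, and we can choose the entries of the tuple one at a time.

(ii) Let $A_0$ be an open abelian subgroup and let $\Sigma \subseteq Q$ be finite. Then $A = A_0 \cap C_G(\Sigma)$ is open and abelian, and $\Sigma \subseteq C_G(A)$. The quotient $C_G(A)/A$ is discrete and amenable. As $A$ is abelian, $C_G(A)$ is amenable as a discrete group. So the same holds for every finitely generated subgroup of $Q$, and hence for $Q$.
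\end{proof}

\begin{theorem}\label{Thm=Rokhlin}
Let $F \subseteq G \setminus Q$ be finite, let $U$ be a neighbourhood and let $\epsilon > 0$. There exist $\nu \in \C[G]$ supported in $U$ with $\nu(e) = 1$, and a projection $P \in \lambda(U)''$, such that
\[
\Vert (1 - P) \lambda(\nu) \Vert \leq \epsilon \qquad \textrm{and} \qquad \Vert P \lambda(g) P \Vert \leq \epsilon, \quad g \in F.
\]
\end{theorem}
\begin{proof}
If $F$ is empty take $P = 1$ and $\nu = \delta_e$. Otherwise we may assume that $F = F^{-1}$.

\vspace{0.3cm}

\noindent {\it Step 1: A group of infinitesimal elements.} For $g \in F$ the closed subgroup $C_G(g)$ is nowhere dense, so every neighbourhood meets infinitely many of its left cosets. We can therefore choose inductively symmetric open neighbourhoods $U \supseteq U_1 \supseteq U_2 \supseteq \ldots$ and elements $l_{j,g,s} \in U_j$, for $g \in F$ and $1 \leq s \leq j$, such that for all $j \geq 1$ and $g \in F$:
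\begin{enumerate}[(a)]
\item $U_{j+1}^2 \subseteq U_j$ and $g U_{j+1} g^{-1} \subseteq U_j$;
\item for each $k \in U_{j+1}$ the elements $l_{j,g,s} \, kg \, l_{j,g,s}^{-1}$, $1 \leq s \leq j$, are distinct.
\end{enumerate}
Indeed, given $U_j$ we pick the $l_{j,g,s}$ so that (b) holds for $k = e$, and then we take $U_{j+1}$ small enough.

Fix a free ultrafilter $\omega$ on $\mathbb{N}$; `almost all' refers to $\omega$. Let $G^\omega$ be the group of all sequences in $G$, two sequences being identified if they agree for almost all indices. We give $G^\omega$ the discrete topology and embed $G$ as the constant sequences. Set
\[
\cN = \{ (k_i)_i \in G^\omega \mid \textrm{for every } j \textrm{ we have } k_i \in U_j \textrm{ for almost all } i \}.
\]
By (a) this is a subgroup that is normalized by $F$. Let $B$ be the group von Neumann algebra of $\cN$, seen inside that of $G^\omega$. It has a faithful normal tracial state $\tau$, so it is countably decomposable. We identify group elements with the corresponding unitaries, and in this proof $\Vert \cdot \Vert_2$ refers to $\tau$. Conjugation by $g \in F$ defines an automorphism $\alpha_g$ of $B$.

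\vspace{0.3cm}

\noindent {\it Step 2: Each $\alpha_g$ is properly outer.} Let $k = (k_i)_i \in \cN$. Let $j(i)$ be the largest $j \leq i$ with $k_i \in U_{j+1}$. This is defined for almost all $i$, and $j(i) \rightarrow \infty$ along $\omega$. So for every $s \geq 1$ the sequence $l_s = (l_{j(i),g,s})_i$ defines an element of $\cN$. By (b) the elements $l_s \, kg \, l_s^{-1}$, $s \geq 1$, are distinct. Thus all orbits of the conjugation action of $\cN$ on the coset $\cN g$ are infinite.

Now let $y \in B$ satisfy $y \alpha_g(b) = by$ for all $b \in B$. Then $yg$ commutes with $\cN$. Its Fourier coefficients are square summable, supported in $\cN g$ and constant on these orbits. Hence $y = 0$.

\vspace{0.3cm}

\noindent {\it Step 3: A sum of squares with spectrum near $0$.} Put $\theta = \epsilon^2/4$ and take $\delta > 0$ such that $\# F \cdot \delta^2 < \theta/2$. Applying Theorem \ref{Thm=Connes} once for each $g \in F$, we find a non-zero projection $q \in B$ with $\Vert q \alpha_g(q) \Vert \leq \delta$ for all $g \in F$. Then the inequality
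\begin{equation}\label{Eqn=Energy}
\Vert (1-b) q \Vert_2^2 + \sum_{g \in F} \Vert q \alpha_g(b) \Vert_2^2 < \frac{\theta}{2} \tau(q)
\end{equation}
holds for $b = q$. Its left hand side is $\Vert \cdot \Vert_2$-continuous in $b$, so it also holds for some $b \in \C[\cN]$. Fix such a $b$ and set
\begin{equation}\label{Eqn=h}
h = (1-b)^\ast (1-b) + \sum_{g \in F} g b b^\ast g^{-1} \in \C[\cN].
\end{equation}
The left hand side of \eqref{Eqn=Energy} is $\tau(qhq)$. So $h \geq \theta/2$ fails, and
\[
\gamma := \tau( 1_{[0, \theta/2]}(h) ) > 0.
\]

\vspace{0.3cm}

\noindent {\it Step 4: Return to $G$.} Write $b = \sum_a c_a k^{(a)}$ as a finite sum with $c_a \in \C$ and $k^{(a)} = (k^{(a)}_i)_i \in \cN$. Put $b_i = \sum_a c_a k_i^{(a)} \in \C[G]$ and define $h_i \in \C[G]$ from $b_i$ by the formula \eqref{Eqn=h}. The spectra of $h$ and of all $\lambda(h_i)$ lie in $[0,L]$, where
\[
L = \theta + (1 + \# F) \Big( 1 + \sum_a \vert c_a \vert \Big)^2.
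\]
Choose a real polynomial $\beta$ with
\[
\beta \geq 0 \textrm{ on } [0,L], \qquad \beta \geq 1 \textrm{ on } [0, \theta/2], \qquad \beta \leq \epsilon \gamma \textrm{ on } [\theta, L].
\]
Then $\tau(\beta(h)) \geq \gamma$.

Expand $h$ and $\beta(h)$ as finite linear combinations of words in the elements $k^{(a)}$ and $g k^{(a)} g^{-1}$ and their inverses. Taking the $i$-th coordinate of each word gives $h_i$ and $\beta(h_i)$. For almost all $i$, each of these finitely many words has its $i$-th coordinate in $U$, and this coordinate equals $e$ if and only if the word is trivial in $\cN$. Fix such an $i$. Then $h_i$ and $\beta(h_i)$ are supported in $U$, and the coefficient of $\beta(h_i)$ at $e$ is $\tau(\beta(h))$. We set
\[
\nu = \tau(\beta(h))^{-1} \beta(h_i), \qquad P = 1_{[0,\theta]}( \lambda(h_i) ).
\]
Then $\nu(e) = 1$, $P \in \lambda(U)''$ and $\Vert (1-P) \lambda(\nu) \Vert \leq \epsilon$. From $P \lambda(h_i) P \leq \theta$ we get
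\[
\Vert (1 - \lambda(b_i)) P \Vert \leq \theta^{\frac{1}{2}}, \qquad \Vert P \lambda(g) \lambda(b_i) \Vert \leq \theta^{\frac{1}{2}}, \quad g \in F.
\]
Therefore
\[
\Vert P \lambda(g) P \Vert \leq \Vert P \lambda(g) (1 - \lambda(b_i)) P \Vert + \Vert P \lambda(g) \lambda(b_i) P \Vert \leq 2 \theta^{\frac{1}{2}} = \epsilon. \qedhere
\]
\end{proof}

\begin{corollary}\label{Cor=Test}
Let $F, U, \epsilon$ be as in Theorem \ref{Thm=Rokhlin} and let $2 \leq p \leq \infty$. There exist $x \in \lambda(C_c(U))$ with $\Vert x \Vert_p = 1$ and a projection $P \in \lambda(U)''$ such that
\[
\Vert x - PxP \Vert_p \leq \epsilon \qquad \textrm{and} \qquad \Vert P \lambda(g) P \Vert \leq \epsilon, \quad g \in F.
\]
\end{corollary}
\begin{proof}
Let $W$ be a symmetric neighbourhood with $W^4 \subseteq U$. Take $\nu$ and $P$ from Theorem \ref{Thm=Rokhlin} for $F$, $W$ and $\epsilon/4$. By Lemma \ref{Lem=Lower} with exponent $2p$ there is $f \in C_c(W)$ such that $v = \lambda(\nu) \lambda(f)$ satisfies $\Vert v \Vert_{2p} = 1$ and $\Vert \lambda(f) \Vert_{2p} \leq 2$. Then $\Vert (1-P) v \Vert_{2p} \leq \epsilon/2$. Put $x = v v^\ast \in \lambda(C_c(U))$. We have $\Vert x \Vert_p = 1$ and
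\[
x - PxP = (1-P) v v^\ast + P v v^\ast (1-P),
\]
so H\"older's inequality finishes the proof.
\end{proof}

\begin{remark}
The following picture motivated the construction; it is not used in any proof. For a Lie group one may think of $x$ as a wave packet at $e$ with a very large frequency $\zeta$ in the dual of the Lie algebra. Conjugation by $g$ moves $\zeta$ by the coadjoint action, and packets with distant frequencies are almost orthogonal. The elements that fix every frequency form the kernel of the adjoint representation, which is exactly $Q$.
\end{remark}

\section{Transference and conclusion of the main theorems}\label{Sect=Conclusion}

We now combine Corollaries \ref{Cor=Freeze} and \ref{Cor=Test}. We allow coefficients in $\C[Q]$ so that one statement serves both main theorems. For connected non-abelian groups only scalar matrices $Y$ are needed.

\begin{theorem}\label{Thm=Transfer}
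Let $2 \leq p \leq \infty$ and let $m$ be an $L^p$-Fourier multiplier that is locally in $A(G)$. Let $t_1, \ldots, t_n \in G$ lie in pairwise distinct cosets of $Q$. Let $Y \in M_n(\C[Q])$ and define $Y^m \in M_n(\C[Q])$ by
\[
Y^m_{ij}(s) = m(t_i s t_j^{-1}) Y_{ij}(s), \qquad s \in Q.
\]
For every neighbourhood $U$ and every $\epsilon > 0$ there is $x \in \lambda(C_c(U))$ with $\Vert x \Vert_p = 1$ and
\[
\Vert \lambda(Y^m) (1 \otimes x) \Vert_p \leq \Vert T_m \Vert_{p \to p} \, \Vert \lambda(Y) (1 \otimes x) \Vert_p + \epsilon.
\]
\end{theorem}
\begin{proof}
Let $\Sigma \subseteq Q$ be the union of the supports of the entries of $Y$, and let $0 < \delta < 1/n$. After shrinking $U$ we may assume that $U \subseteq C_G(\Sigma)$, and that the conclusion of Corollary \ref{Cor=Freeze} holds with constant $\delta$ for all pairs $(g,h) = (t_i s, t_j^{-1})$ with $s \in \Sigma$. Take $x$ and $P$ from Corollary \ref{Cor=Test} for $F = \{ t_i^{-1} t_j \mid i \neq j \}$, $U$ and $\delta$. For $Z \in \{ Y, Y^m \}$ put
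\[
\Phi(Z) = \sum_{i,j} \lambda(t_i) \lambda(Z_{ij}) \, x \, \lambda(t_j)^\ast, \qquad \vert Z \vert_1 = \sum_{i,j} \sum_{s \in \Sigma} \vert Z_{ij}(s) \vert.
\]
By the choice of $U$,
\begin{equation}\label{Eqn=Intertwine}
\Vert T_m(\Phi(Y)) - \Phi(Y^m) \Vert_p \leq \delta \vert Y \vert_1.
\end{equation}

Next we estimate the norm of $\Phi(Z)$. Put $Z_0 = \lambda(Z)(1 \otimes PxP)$, so that $\Vert Z_0 \Vert_p \leq \vert Z \vert_1$. Since $P \in \lambda(U)''$ commutes with $\lambda(\Sigma)$, we have $Z_0 = (1 \otimes P) Z_0 (1 \otimes P)$. Consider the row matrix
\[
R = ( \lambda(t_1) P, \ldots, \lambda(t_n) P ).
\]
The matrix $R^\ast R = [ P \lambda(t_i^{-1} t_j) P ]_{i,j}$ satisfies
\[
(1 - n\delta) (1 \otimes P) \leq R^\ast R \leq (1 + n\delta) (1 \otimes P).
\]
By polar decomposition $\Vert R Z_0 R^\ast \Vert_p = \Vert \, \vert R \vert Z_0 \vert R \vert \, \Vert_p$, and therefore
\[
(1 - n\delta) \Vert Z_0 \Vert_p \leq \Vert R Z_0 R^\ast \Vert_p \leq (1 + n\delta) \Vert Z_0 \Vert_p.
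\]
The operator $R Z_0 R^\ast$ arises from $\Phi(Z)$ by replacing $x$ with $PxP$, and $Z_0$ arises from $\lambda(Z)(1 \otimes x)$ in the same way. Each of these replacements changes the $L^p$-norm by at most $\delta \vert Z \vert_1$. We conclude that
\begin{equation}\label{Eqn=AlmostIsometric}
\big\vert \, \Vert \Phi(Z) \Vert_p - \Vert \lambda(Z)(1 \otimes x) \Vert_p \, \big\vert \leq (n+2) \delta \vert Z \vert_1.
\end{equation}
Since $n$, $\vert Y \vert_1$ and $\vert Y^m \vert_1$ do not depend on $\delta$, the theorem follows from \eqref{Eqn=Intertwine} and \eqref{Eqn=AlmostIsometric} by taking $\delta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=MainLp}]
By duality we may assume that $p \geq 2$. Suppose first that $m$ is locally in $A(G)$, which is automatic for $p = \infty$. If $g_1, \ldots, g_n$ lie in distinct cosets of $Q$, apply Theorem \ref{Thm=Transfer} with $t_i = g_i$ and $Y_{ij} = c_{ij} \delta_e$. Since $\Vert c \otimes x \Vert_p = \Vert c \Vert_{S_p^n}$ for every scalar matrix $c$, and $\epsilon$ is arbitrary, we obtain \eqref{Eqn=MainLp}. By Lemma \ref{Lem=QuasiCenter}(i) and the continuity of $m$, the inequality \eqref{Eqn=MainLp} then holds for all tuples.

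For $p < \infty$ and general continuous $m$, apply this to $\phi \ast m$ and use \eqref{Eqn=Regularize}. As the support of $\phi$ shrinks to $e$ we have $\phi \ast m \rightarrow m$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Main}]
Let $m \in MA(G)$. By \eqref{Eqn=BF} it suffices to prove that $\Vert m \Vert_{\Sch, \infty} \leq \Vert T_m \Vert_{\infty \to \infty}$. If $G$ has no open abelian subgroup this is Theorem \ref{Thm=MainLp}. Otherwise $Q$ is amenable as a discrete group, by Lemma \ref{Lem=QuasiCenter}(ii). In that case we merge the points that lie in the same coset, as in Smith's proof of the complete boundedness of bimodule maps \cite{Smith}.

Let $g_1, \ldots, g_N \in G$, let $c \in M_N(\C)$ and let $\xi, \eta \in \C^N$ be unit vectors. We must show that
\begin{equation}\label{Eqn=Goal}
\Big\vert \sum_{a,b} \overline{\eta_a} \, m(g_a g_b^{-1}) \, c_{ab} \, \xi_b \Big\vert \leq \Vert T_m \Vert_{\infty \to \infty} \Vert c \Vert.
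\end{equation}
By density we may assume that no coordinate of $\xi$ or $\eta$ vanishes. Let $t_1 Q, \ldots, t_n Q$ be the distinct cosets that contain some $g_a$, and write $g_a = t_{i(a)} s_a$ with $s_a \in Q$. Let $\Lambda$ be the group generated by $s_1, \ldots, s_N$. Define a unit vector $\widehat{\xi} \in \C^n$ and an $N \times n$ matrix $J_\xi$ over $\C[\Lambda]$ by
\[
\widehat{\xi}_j = \Big( \sum_{i(b) = j} \vert \xi_b \vert^2 \Big)^{\frac{1}{2}}, \qquad (J_\xi)_{b,j} = \delta_{i(b), j} \, \frac{\xi_b}{\widehat{\xi}_j} \, s_b^{-1}.
\]
Define $\widehat{\eta}$ and $J_\eta$ likewise. Then $J_\xi^\ast J_\xi = J_\eta^\ast J_\eta = 1$. So $Y = J_\eta^\ast \, c \, J_\xi \in M_n(\C[\Lambda])$ satisfies $\Vert \lambda(Y) \Vert \leq \Vert c \Vert$.

Let $\chi$ be the trivial character of $\Lambda$. Since $t_{i(a)} s_a s_b^{-1} t_{i(b)}^{-1} = g_a g_b^{-1}$, the sum in \eqref{Eqn=Goal} equals
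\[
\sum_{i,j} \widehat{\eta}_i \, \chi(Y^m_{ij}) \, \widehat{\xi}_j.
\]
As $\Lambda$ is amenable, $\chi$ is weakly contained in $\lambda_\Lambda$, and so the modulus of this sum is at most $\Vert \lambda_\Lambda(Y^m) \Vert$. Given $0 < \epsilon < 1$, take $U$ from Lemma \ref{Lem=MatrixLower} for $Z = Y^m$, and then $x$ from Theorem \ref{Thm=Transfer} with $p = \infty$. We find
\[
(1-\epsilon) \Vert \lambda_\Lambda(Y^m) \Vert \leq \Vert \lambda(Y^m)(1 \otimes x) \Vert_\infty \leq \Vert T_m \Vert_{\infty \to \infty} \Vert c \Vert + \epsilon.
\]
Letting $\epsilon \searrow 0$ gives \eqref{Eqn=Goal}.
\end{proof}

\section{Examples and consequences}\label{Sect=Examples}

We first list some groups that are covered by Theorem \ref{Thm=Main}. We then show to what extent the hypotheses of the main theorems are necessary.

\begin{corollary}\label{Cor=Examples}
We have $MA(G) = M_0A(G)$ isometrically in each of the following cases.
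\begin{enumerate}[(i)]
\item $G$ is almost connected; in particular $G$ may be any connected Lie group.
\item $G = \mathbf{G}(k)$ for a smooth linear algebraic group $\mathbf{G}$ over a local field $k$.
\item $G$ is the automorphism group of a regular tree of finite degree at least $3$.
\item $G = \R^n \rtimes \Gamma$ for any subgroup $\Gamma \subseteq {\rm GL}(n,\R)$ with the discrete topology.
\item $G = G_1 \times G_2$, where $G_1$ has no open abelian subgroup and $G_2$ is arbitrary.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $A$ be an open abelian subgroup. In case (i) it has finite index, so $G$ is amenable. In case (ii) its Zariski closure contains the identity component of $\mathbf{G}$. This component is then commutative and again $G$ is amenable. In case (iv) we have $\R^n \subseteq A$, so $C_G(A) \subseteq C_G(\R^n) = \R^n$. In the cases (iii) and (v) no such $A$ exists; for (iii) note that the pointwise stabilizer of a finite set of vertices is not abelian.
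\end{proof}

Below $\mathbb{F}_2$ is the discrete free group on two generators.

\begin{corollary}\label{Cor=Linear}
Let $G$ be a locally compact group which, as an abstract group, embeds in ${\rm GL}(n,k)$ for some field $k$. The following are equivalent.
\begin{enumerate}[(i)]
\item $MA(G) = M_0A(G)$.
\item No open subgroup of $G$ is isomorphic to $A \times \mathbb{F}_2$ with $A$ abelian.
\item The centralizer of every open abelian subgroup of $G$ is amenable.
\end{enumerate}
The implications {\rm (iii)} $\Rightarrow$ {\rm (i)} $\Rightarrow$ {\rm (ii)} hold for all locally compact groups.
\end{corollary}
\begin{proof}
Theorem \ref{Thm=Main} gives (iii) $\Rightarrow$ (i).

Suppose that $H = A \times \mathbb{F}_2$ is open in $G$. By \cite{Bozejko} there is $m_0 \in MA(\mathbb{F}_2)$ with $\Vert m_0 \Vert_{\Sch, \infty} = \infty$. As $A$ is abelian, $A(H)$ is the Bochner space $L^1(\widehat{A}; A(\mathbb{F}_2))$, so $1 \otimes m_0 \in MA(H)$. Since $H$ is open, restriction $A(G) \rightarrow A(H)$ and extension by zero $A(H) \rightarrow A(G)$ are contractive. So the extension $m$ of $1 \otimes m_0$ by zero lies in $MA(G)$, whereas $\Vert m \Vert_{\Sch, \infty} = \infty$. This proves (i) $\Rightarrow$ (ii).

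Finally let $A$ be open and abelian with $C_G(A)$ non-amenable. Then $C_G(A)$ is also non-amenable as a discrete group, so by the Tits alternative \cite{Tits} it contains a copy of $\mathbb{F}_2$. This copy has trivial center and hence meets $A$ trivially. Together with $A$ it generates an open subgroup isomorphic to $A \times \mathbb{F}_2$. This proves (ii) $\Rightarrow$ (iii).
\end{proof}

\begin{corollary}\label{Cor=Amenable}
Let $G$ be second countable, unimodular, amenable and not discrete. Let $1 < p < \infty$ with $p \neq 2$. Every $L^p$-Fourier multiplier on $G$ is completely bounded if and only if $G$ has no open abelian subgroup. In that case $\Vert T_m \Vert_{\cb, p} = \Vert T_m \Vert_{p \to p}$ for every $L^p$-Fourier multiplier $m$.
\end{corollary}
\begin{proof}
We may assume that $p > 2$. Suppose that $G$ has no open abelian subgroup and let $m$ be an $L^p$-Fourier multiplier. Let $\phi$ be as in Section \ref{Sect=Multipliers} and let $u \in A(G)$ have compact support and norm at most $1$. Then $w = u \cdot (\phi \ast m)$ lies in $A(G)$. By \eqref{Eqn=CS}, Theorem \ref{Thm=MainLp}, Lemma \ref{Lem=Slice} and \eqref{Eqn=Regularize},
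\[
\Vert T_w \Vert_{\cb, p} = \Vert w \Vert_{\Sch, p} \leq \Vert T_w \Vert_{p \to p} \leq \Vert T_m \Vert_{p \to p}.
\]
By amenability we can let $u$ tend to $1$ uniformly on compact sets, while the support of $\phi$ shrinks to $e$. Then $w \rightarrow m$ boundedly and locally in $L^1$. By \eqref{Eqn=Trivial} we get $T_w \rightarrow T_m$ pointwise on the dense subspace $\lambda(C_c(G))$ of $L^p(\Gh)$. Hence $\Vert T_m \Vert_{\cb, p} \leq \Vert T_m \Vert_{p \to p}$.

Conversely, an open abelian subgroup $A$ is infinite because $G$ is not discrete. By \cite{Arhancet} there is a bounded Fourier multiplier on $L^p(\widehat{A})$ that is not completely bounded. Composing it with the trace preserving conditional expectation of $L^\infty(\Gh)$ onto $L^\infty(\widehat{A})$ gives such a multiplier on $G$.
\end{proof}

\begin{remark}
Let $G$ be as in Theorem \ref{Thm=Main}. The properties of $M_0A(G)$ now carry over to $MA(G)$. For example, $G$ is weakly amenable as soon as $A(G)$ has an approximate identity that is bounded in the multiplier norm, and the best bound is the Cowling-Haagerup constant. Further, if $m \in MA(G)$ and $T_m$ is positive, then $\Vert T_m \Vert_{\cb, \infty} = \Vert T_m \Vert_{\infty \to \infty} = m(e)$ and $T_m(1) = m(e) 1$. So $T_m$ is completely positive and $m$ is positive definite. This fails on free groups \cite[Section 4]{DCH}.
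\end{remark}

\begin{remark}
Let $G = {\rm SL}(n,\R)$ with $n \geq 3$, and let $p > 4$. By \cite[Theorem E]{LafforgueDeLaSalle} no net $(u_i)_i$ in $A(G)$ converges to $1$ uniformly on compact sets with $\sup_i \Vert u_i \Vert_{\Sch, p} < \infty$. Theorem \ref{Thm=MainLp} shows that even $\sup_i \Vert T_{u_i} \Vert_{p \to p} < \infty$ is impossible. In the same way, every necessary condition for continuous Herz-Schur multipliers on $S_p(L^2(G))$, such as those of \cite[Theorem B]{PRS}, applies to continuous $L^p$-Fourier multipliers that are merely bounded. This is the norm that is estimated in \cite{Caspers}.
\end{remark}

\begin{remark}
Two cases are not decided here. Theorem \ref{Thm=Main} and Corollary \ref{Cor=Linear} leave out the groups in which some open abelian subgroup has a non-amenable centralizer, while no such centralizer contains $\mathbb{F}_2$. Also, for $p < \infty$ and non-amenable $G$ we do not claim that $T_m$ itself is completely bounded. The step from the Schur multiplier back to the Fourier multiplier uses amenability, and on free groups it is known to fail \cite{GPPW}.
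\end{remark}

\end{document}
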